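# Local cohomology over singular rings: an algorithm and its limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Walther gave algorithms for the local cohomology modules $H^i_I(R)$ and the cohomological dimension $\operatorname{cd}(R,I)$ of smooth algebras in characteristic zero, and left the singular case open in all characteristics. We extend his algorithm to rings of invariants of reductive groups. We then show that no extension to all singular rings exists. Over any computable field, the vanishing of $H^i_I(R)$ is $\Pi^0_2$-complete, even for normal domains. In every prime characteristic, $\operatorname{cd}(R,I)$ is uncomputable already for normal hypersurfaces. The proof also shows that tight closure membership and equality of Hilbert–Kunz multiplicities are undecidable.

## 1. Introduction

Throughout, $K$ is a computable field. Algebras, ideals and modules are given by finite presentations. Recall that $\operatorname{cd}(R,I)$ is the largest $i$ with $H^i_I(R)\neq0$.

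### Previous results

For a polynomial ring $R$, the vanishing of $H^i_I(R)$ is decidable, and hence $\operatorname{cd}(R,I)$ is computable. This is due to Lyubeznik [Ly] in characteristic $p$ and to Walther [Wa] in characteristic zero. Walther also treats smooth algebras. Oaku and Takayama [OT] allow holonomic $D$-modules as coefficients, and Àlvarez Montaner and Leykin [AL] compute supports.

For singular $R$, Walther wrote [Wa, §6.4]:

> no algorithms for the computation of either $H^i_I(R)$ or $\operatorname{cd}(R,I)$ are known, irrespective of the characteristic of the base field.

Since then, Helm and Miller [HM] have treated monomial supports in semigroup rings. Finiteness theorems are known for toric rings [Hs] and for direct summands of regular rings [AHN]. On the other hand, Bhatt and Ma [BM] recently showed that the support of $H^2_I(R)$ need not be closed. To my knowledge, neither of Walther's two problems had been settled in any characteristic.

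### New results

**Theorem A.** *Let $\operatorname{char}K=0$. There is an algorithm that takes a reductive group $G\subseteq GL_n$, an ideal $I$ of $R=K[x_1,\dots,x_n]^G$ and an integer $i$, and decides whether $H^i_I(R)=0$. It also finds finitely many generators of $H^i_I(R)$ over the ring of invariant differential operators. In particular, $\operatorname{cd}(R,I)$ is computable.*

The case $G=1$ is Walther's. Theorem A covers arbitrary ideals in normal toric rings, linear quotient singularities and generic determinantal rings. Its proof is short. The main results are the following three theorems.

**Theorem B.** *Over any computable field $K$, each of the following problems is $\Pi^0_2$-complete.*

1. *Given a finitely generated module $M$ over $S=K[x_1,\dots,x_4,z_1,\dots,z_4]$, decide whether $H^2_{(x_1,\dots,x_4)}(M)=0$.*
2. *Given a finitely generated $K$-algebra $R$ of dimension $8$ and an ideal $I$, decide whether $H^2_I(R)=0$.*
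3. *Given a finitely generated normal $K$-domain $R$ and an ideal $I$, decide whether $H^4_I(R)=0$.*

So these problems remain undecidable even with an oracle for the halting problem. The degree $2$ is optimal: $H^0_I(M)$ is computable, and $H^1_I(M)=0$ if and only if $\operatorname{Ext}^1_R(R/I,M/H^0_I(M))=0$.

**Theorem C.** *Fix a prime $p$. No algorithm computes $\operatorname{cd}(R,I)$ for normal hypersurface domains $R=\mathbb F_p[X_1,\dots,X_n]/(f)$ and ideals $I=(X_1,\dots,X_s)$. More precisely, deciding from $(n,s,f)$ whether $\operatorname{cd}(R,I)<s$ is $\Sigma^0_1$-complete.*

By flat base change, the cohomological dimension is then uncomputable over every field of characteristic $p$.

In a domain of characteristic $p$, an element $z$ lies in the *tight closure* $J^*$ if some $c\ne0$ satisfies $cz^q\in J^{[q]}$ for all large powers $q$ of $p$.

**Theorem D.** *Fix a prime $p$. No algorithm decides whether $z\in J^*$, given a positively graded finitely generated $\mathbb F_p$-domain $R$, a homogeneous $R_+$-primary ideal $J$ and a homogeneous element $z$. No algorithm decides whether two such ideals have the same Hilbert–Kunz multiplicity.*

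Thus Walther's problem on $H^i_I(R)$ has a negative answer in every characteristic, and his problem on $\operatorname{cd}(R,I)$ has a negative answer in every positive characteristic. **I do not settle whether $\operatorname{cd}(R,I)$ is computable for all finitely generated $\mathbb Q$-algebras.**

Sections 2 and 3 are independent of the rest. Sections 4–6 form one argument and prove Theorems D and C.

## 2. Proof of Theorem A

Put $S=K[x_1,\dots,x_n]$, let $\mathcal D$ be its Weyl algebra, and write $I=(f_1,\dots,f_r)$. The Čech complex of $S$ on the $f_j$ consists of rational $G$-modules, and its invariants form the Čech complex of $R$. Taking invariants is exact, so
$$H^i_I(R)=\mathcal H^G,\qquad\text{where }\mathcal H=H^i_{IS}(S).$$

Walther's algorithm [Wa, Algorithm 6.1] gives finitely many cocycles that generate $\mathcal H$ over $\mathcal D$. It also tests whether a given cocycle is a coboundary. Choose $l$ and $l'$ so that these generators have denominators $(f_{j_1}\cdots f_{j_i})^l$ and numerators of degree at most $l'$. The space $W$ of all cocycles of this form is finite-dimensional, $G$-stable and computable. The equivariant surjection $\mathcal D\otimes_KW\to\mathcal H$ induces a surjection
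$$(\mathcal D\otimes W)^G\to H^i_I(R).$$

The filtration of $\mathcal D$ by total degree is $G$-stable, with associated graded ring $K[x,\xi]$. Derksen's algorithm [De] computes homogeneous generators of $(K[x,\xi]\otimes\operatorname{Sym}W)^G$. Let $d$ bound their degrees. Then $(K[x,\xi]\otimes W)^G$ is generated over $K[x,\xi]^G$ in degrees at most $d$.

By exactness of invariants and induction on the filtration, $(\mathcal D\otimes W)^G$ is generated over $\mathcal D^G$ by the finite-dimensional space $(\mathcal D_{\le d}\otimes W)^G$. Compute a basis of this space. The corresponding cocycles generate $H^i_I(R)$ over $\mathcal D^G$, and $H^i_I(R)=0$ exactly when they are all coboundaries. ∎

## 3. Proof of Theorem B

Vanishing says that for every Čech cocycle there exists a cochain bounding it. So all three problems lie in $\Pi^0_2$.

For hardness we use Conway's Fractran. A *program* is a finite list of positive fractions. It defines a partial map $\tau$ on the positive integers: $\tau(n)=n\varphi$, where $\varphi$ is the first fraction in the list with $n\varphi\in\mathbb Z$. The program *halts on $n$* if some iterate of $\tau$ is undefined at $n$. Deciding whether a program halts on every positive integer is $\Pi^0_2$-complete [EGH, Theorem 2.2].

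### Modules

Fix a program, and let $m$ be the product of its denominators. For each $1\le r\le m$, one of two cases holds.

- There are positive integers $a_r,b_r$ with $\tau(mj+r)=a_rj+b_r$ for all $j\ge0$.
- The map $\tau$ is undefined at every $mj+r$. We then call $r$ *terminal* and put $a_r=1$.

Let $c=m\prod_ra_r$ and $I=(x_1,\dots,x_4)\subset S$. Put
$$V_r=K[s_1,s_2,t_1,t_2,u],\qquad W=K[w_1,w_2,y].$$
In $V_r$ write $s_i'=s_iu^{c/m}$ and $t_i'=t_iu^{c/a_r}$. Make these rings into $S$-algebras by the following assignments, for $i=1,2$:

| | $x_i$ | $x_{i+2}$ | $z_i$ | $z_{i+2}$ |
|---|---|---|---|---|
| in $V_r$ | $s_i+t_i$ | $s_it_i$ | $s_i'+t_i'$ | $s_i't_i'$ |
| in $W$ | $w_i$ | $0$ | $w_iy^c$ | $0$ |

The substitutions $(s,t,u)\mapsto(w,0,y^m)$ and $(s,t,u)\mapsto(0,w,y^{a_r})$ are both $S$-algebra maps $V_r\to W$. So there is an $S$-linear map $\Phi:V=\bigoplus_rV_r\to yW$, given on $V_r$ by
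$$\Phi(v)=y^r\,v(w,0,y^m)-y^{b_r}\,v(0,w,y^{a_r}).$$
The second term is omitted if $r$ is terminal.

**Lemma 3.1.** *The cokernel of $\Phi$ is killed by $I$. It vanishes if and only if the program halts on every input.*

*Proof.* Every monomial involving some $s_i$ or $t_i$ maps into $(w_1,w_2)yW$. The elements $\Phi(s^\alpha u^j)=w^\alpha y^{mj+r}$ with $\alpha\neq0$ span this submodule. Hence the cokernel is killed by $I$. It is the quotient of $yK[y]$ by the span of the elements
$$y^n-y^{\tau(n)}\quad(\tau(n)\text{ defined}),\qquad y^n\quad(\tau(n)\text{ undefined}).$$

If the program halts on $n$, then $y^n$ lies in this span by telescoping. Conversely, consider the linear functional sending $y^n$ to $0$ if the program halts on $n$, and to $1$ otherwise. It kills the span, and it is nonzero if the program fails to halt on some input. ∎

Let $V'_r\subset V_r$ be the $S$-submodule generated by the monomials $s_1^is_2^ju^l$ with $i,j\le2$ and $l\le3c$. Put
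$$M=\ker\Phi\cap\bigoplus_rV'_r.$$
This module is finitely generated. A presentation is computable over the prime field by syzygy computations and elimination.

**Lemma 3.2.** $H^2_I(M)\cong\operatorname{coker}\Phi$.

*Proof.* Each of $s_1,s_2,s_1',s_2'$ satisfies a monic quadratic equation over $S$. So the subring $T_r=K[s,t,s',t']$ of $V_r$ is generated as an $S$-module by the squarefree products of these four elements. Hence $V'_r$ contains $\sum_{l<c}T_ru^l$.

Every element of $V_r$ is carried into this $T_r$-module by a high power of each $s_i$ and each $t_i$. Thus $V_r/V'_r$ is $I$-torsion. So is $\ker\Phi/M$, and therefore $H^2_I(M)=H^2_I(\ker\Phi)$.

The radical of $IV_r$ is $(s_1,s_2,t_1,t_2)$, and $IW=(w_1,w_2)$. So $H^j_I(V)=0$ for $j\le3$, and $H^j_I(yW)=0$ for $j\le1$. It follows that
$$H^2_I(\ker\Phi)\cong H^1_I(\operatorname{im}\Phi)\cong H^0_I(\operatorname{coker}\Phi)=\operatorname{coker}\Phi.\qquad∎$$

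The two lemmas prove (1). For (2), take the square-zero extension $R=S\oplus M$. Since $H^2_I(S)=0$, we have $H^2_{IR}(R)=H^2_I(M)$.

### Normal domains

For (3) we use a generic Bourbaki sequence, following an idea of Evans and Griffith [EG].

Let $S_1=S[x_5,x_6,x_7]$, with the new variables acting as zero on $M$, and let $I_1=(x_1,\dots,x_7)$. Let $N$ be a third syzygy of $M$ over $S_1$. Add free summands so that its rank $\rho$ is at least $2$. Since $H^j_{I_1}(S_1)=0$ for $j\le6$, we have $H^5_{I_1}(N)\cong H^2_I(M)$.

Choose generators $n_1,\dots,n_l$ of $N$. Let $Z$ be an $l\times(\rho-1)$ matrix of new variables, and put $S_2=S_1[Z]$. Define
$$\psi:S_2^{\rho-1}\to N[Z],\qquad e_j\mapsto\sum_iZ_{ij}n_i.$$
Let $\Omega\subseteq\operatorname{Spec}S_2$ be the preimage of the free locus of $N$. Since $N$ is a third syzygy over a regular ring, $\Omega$ contains every prime of height at most $3$.

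Locally over the free locus, a linear change of the variables $Z$ turns $\psi$ into a generic $\rho\times(\rho-1)$ matrix. Hence $\psi$ is injective. By Hilbert–Burch, its cokernel on $\Omega$ is locally isomorphic to the ideal of maximal minors. That ideal is prime of height two and has normal quotient [BV].

At primes outside $\Omega$, the module $N[Z]$ has depth at least $3$ and $S_2$ has depth at least $4$. So $\operatorname{coker}\psi$ has depth at least $3$ there.

Thus $\operatorname{coker}\psi$ is torsion-free of rank one. Its dual is free because $S_2$ is factorial. A generator of the dual, which is computable, identifies $\operatorname{coker}\psi$ with an ideal $\mathfrak p$. On $\Omega$ this ideal is locally equal to the ideal of minors, since the dual of an ideal of height two is generated by its inclusion.

Put $R=S_2/\mathfrak p$. On $\Omega$ its spectrum is irreducible and normal. Outside $\Omega$ it has depth at least $2$. So $R$ is a normal domain by Serre's criterion. Finally,
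$$H^4_{I_1}(R)\cong H^5_{I_1}(\mathfrak p)\cong H^5_{I_1}(N[Z])\cong H^2_I(M)[Z].$$
This proves (3). ∎

## 4. Diophantine equations, Cantor sets and symmetric matrices

By the Davis–Putnam–Robinson–Matiyasevich theorem [Ma], deciding whether a nonconstant $P\in\mathbb Z[v_1,\dots,v_r]$ has a zero in $\mathbb N^r$ is $\Sigma^0_1$-complete. We translate this into a question about the signature of a symmetric matrix along a Cantor set. In Section 5, cohomology on an abelian variety will detect the signature, and the Frobenius powers of a single element will produce the Cantor set.

Fix a prime $p$ and put $Q=p^2$. For $x\in\mathbb R^m$ write $|x|=\sum_jx_j$. For a finite set of *digits* $D\subset\mathbb N^m$, put
$$\mathcal C(D)=\Big\{\sum_{i\ge1}Q^{-i}d_i:\ d_i\in D\Big\}.$$

The next lemma uses a penalty term in the spirit of Hatami and Norine [HN].

**Lemma 4.1.** *From $P$ one can compute a finite set $D\subset\mathbb Z_{>0}^m$ on which $|d|$ is constant, and a form $F\in\mathbb Z[x_1,\dots,x_m]$ of positive degree, with the following property. The polynomial $P$ has a zero in $\mathbb N^r$ if and only if $F$ takes a negative value on $\mathcal C(D)$.*

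*Proof.* Use coordinates $(\delta,\eta,\xi)\in\mathbb R\times\mathbb R\times\mathbb R^r$ and the digit set
$$D_0=\{(1,0,0)\}\ \cup\ \big(\{0\}\times\{0,1\}\times\{0,\dots,Q-1\}^r\big).$$
Let $b=\deg P$ and $\tilde P(\eta,\xi)=\eta^bP(\xi/\eta)$. Compute an integer $\Lambda\ge1$ that is a Lipschitz constant for $\tilde P$ on the unit cube in the sup norm. Put
$$\epsilon=(Q-1)\delta-\eta,\qquad F_0=2\cdot4^b\big(\tilde P^2+4\Lambda^2\epsilon^2\big)-\eta^{2b}.$$

Suppose $P(v)=0$ with $v\in\mathbb N^r$. For large $n$ the point $Q^{-n}\big(\tfrac1{Q-1},1,v\big)$ lies in $\mathcal C(D_0)$. There $\tilde P=\epsilon=0$, so $F_0<0$.

Now suppose that $P$ has no zero in $\mathbb N^r$. We claim that on $\mathcal C(D_0)$,
$$(\eta/2)^b\le|\tilde P(\eta,\xi)|+2\Lambda|\epsilon|.\tag{1}$$
Squaring (1) gives $F_0\ge0$.

To prove (1), take a point with digits $(\delta_i,\eta_i,\xi_i)$. We may assume $\eta>0$. Let $n$ be the first index with $\eta_n=1$, so that $\eta/2\le Q^{-n}$. If $2|\epsilon|\ge Q^{-n}$, then (1) is clear. So assume $2|\epsilon|<Q^{-n}$.

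With $\delta_0=\eta_0=0$, we have
$$\epsilon=\sum_{i\ge0}c_iQ^{-i},\qquad c_i=\delta_{i+1}-\delta_i-\eta_i\in\{-1,0,1\}.$$
Let $l$ be the first index with $c_l\ne0$, or $l=\infty$ if there is none. Then $2|\epsilon|\ge Q^{-l}$, so $l>n$.

The equations $c_i=0$ for $i<l$ give $\delta_i=1$ for $n<i\le l$. All the digits in these positions are therefore $(1,0,0)$. Hence $(\eta,\xi)$ is within $Q^{-l}\le2|\epsilon|$ of a point $Q^{-n}(1,v)$ of the unit cube with $v\in\mathbb N^r$. At that point,
$$|\tilde P|=Q^{-nb}|P(v)|\ge(\eta/2)^b.$$
This proves (1).

Finally, choose an integer $\kappa>\max_{d\in D_0}|d|$ and put
$$D=\{(d+(1,\dots,1),\ \kappa-|d|):d\in D_0\}\subset\mathbb Z_{>0}^{r+3}.$$
Then $\mathcal C(D)$ is the image of $\mathcal C(D_0)$ under a rational affine isomorphism onto a hyperplane $|x|=\text{const}>0$. Transport $F_0$ to this hyperplane, homogenize using $|x|$, and clear denominators. ∎

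The next lemma is a version of the symmetric linearization of polynomials (compare [HMV]), with an added positivity condition.

**Lemma 4.2.** *From $F$ one can compute integers $1\le k<g$ and symmetric integer $g\times g$ matrices $M_1,\dots,M_m$ with the following properties, where $M(x)=\sum_jx_jM_j$.*

1. *Each $M_j$ is positive definite on $0\times\mathbb R^{g-k}$.*
2. *Let $x\in\mathbb R^m_{>0}$. If $F(x)<0$, then $M(x)$ is nonsingular and has exactly $k$ negative eigenvalues. If $F(x)\ge0$, then it has exactly $k-1$ negative eigenvalues.*

*Proof.* Write $F=\sum_{|\alpha|=b}F_\alpha x^\alpha$, where now $b=\deg F$. Let $\mathcal E=\{\alpha\in\mathbb N^m:1\le|\alpha|\le b\}$ and $n=\#\mathcal E$. For each $\alpha\in\mathcal E$, choose $j(\alpha)$ with $\alpha'=\alpha-e_{j(\alpha)}\in\mathbb N^m$. In the variables $y_0$ and $y_\alpha,\lambda_\alpha$ $(\alpha\in\mathcal E)$, consider the quadratic form
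$$\Psi_x=|x|\,y_0\sum_{|\alpha|=b}F_\alpha y_\alpha+\sum_{\alpha\in\mathcal E}\lambda_\alpha\big(2n|x|\,y_\alpha-x_{j(\alpha)}y_{\alpha'}\big).$$
It is linear in $x$. Let $M(x)$ be its Hessian in the coordinates $y_0,(\lambda_\alpha-y_\alpha),(y_\alpha)$. Put $k=n+1$ and $g=2n+1$.

On the subspace $y_0=0$, $\lambda=y$, we have $\Psi_{e_j}\ge2n\|y\|^2-n\|y\|^2$. This proves (1).

For (2), make the triangular substitution $y'_\alpha=2n|x|y_\alpha-x_{j(\alpha)}y_{\alpha'}$. Then $y_\alpha$ equals $(2n|x|)^{-|\alpha|}x^\alpha y_0$ plus a linear form in $y'$. So for suitable real numbers $c_\alpha$,
$$\Psi_x=|x|(2n|x|)^{-b}F(x)\,y_0^2+\sum_{\alpha\in\mathcal E}(\lambda_\alpha+c_\alpha y_0)\,y'_\alpha.$$
The last sum consists of $k-1$ hyperbolic planes, which proves (2). ∎

Since $F$ is homogeneous, we may multiply all digits by $gQ(Q-1)$. Write $\mathcal C=\mathcal C(D)$. From now on:

- every coordinate of every digit exceeds $gQ$;
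- $|x|$ takes a constant positive integer value $\sigma$ on $\mathcal C$.

## 5. Proof of Theorem D

The use of indefinite line bundles to produce unusual asymptotic behaviour goes back to Cutkosky [Cu], and in Hilbert–Kunz theory to Brenner [Br].

### 5.1. Divisors on a power of an elliptic curve

Fix an elliptic curve $E$ over $\mathbb F_p$ and put $A=E^g$. Each $v\in\mathbb Z^g$ defines a homomorphism $v:A\to E$. The matrices $vv^T$, for $v=e_i$ and $v=e_i+e_j$ with $i<j$, form a basis of the symmetric integer matrices. Define an additive map $M\mapsto L(M)$ to divisors on $A$ by setting $L(vv^T)=v^*(0)$ on this basis.

Under the product polarization, the homomorphism $A\to\hat A$ attached to $L(M)$ is $M$. The Riemann–Roch, index and Lefschetz theorems [Mu, §§16–17] therefore give the following.

**(A1)** If $M$ is positive definite, then $L(M)$ is ample and $3L(M)$ is very ample. Ample divisors on an abelian variety have no higher cohomology.

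**(A2)** If $M$ is nonsingular with exactly $k$ negative eigenvalues, then $h^k(A,L(M))=|\det M|$.

We also need:

**(A3)** If $M$ is positive definite on a subspace of dimension $g-k+1$, then $H^k(A,L(M))=0$.

Indeed, the subspace can be taken rational. After a change of basis in $GL_g(\mathbb Z)$, the divisor is then ample on the fibres of a projection $A\to E^{k-1}$. Now apply (A1) and the Leray spectral sequence.

Let $s_0,\dots,s_l$ be sections of a divisor $L$ with no common zero, and let $\Gamma$ be any divisor. The Koszul complex of the $s_i$, twisted by $\Gamma$, is exact. Its terms are sums of copies of $\mathcal O(\Gamma-iL)$. Together with (A1), this gives two standard facts.

**(K1)** If $\Gamma-(i+1)L$ is ample for $1\le i\le g$, then $H^0(\Gamma)=\sum_js_jH^0(\Gamma-L)$.

**(K2)** If $\Gamma-iL$ is ample for $0\le i\le l$, then
$$H^0(\Gamma)\Big/\sum_js_jH^0(\Gamma-L)\ \cong\ H^l(\Gamma-(l+1)L).$$

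In (K2) the Koszul complex is an acyclic resolution of its leftmost term. So these isomorphisms are compatible with multiplication by sections.

### 5.2. A multigraded ring

Let $\Pi$ be the diagonal matrix with $k$ ones followed by $g-k$ zeros. By Lemma 4.2(1), we can find an integer $\gamma\ge1$ such that every $M_j+2\gamma\Pi$ is positive definite. Put
$$M_j^+=3M_j+6\gamma\Pi,\qquad L_j=L(M_j^+),\qquad H=L_{m+1}=L(2\Pi),\qquad N=3\gamma\sigma.$$
Then $L_1,\dots,L_m$ are very ample, and
$$\sum_{j=1}^mx_jM_j^+=3M(x)+2N\Pi\qquad\text{for }x\in\mathcal C.\tag{2}$$

The divisor $H$ is pulled back from an ample divisor on $E^k$. It has $k+1$ sections $s_0,\dots,s_k$ with no common zero. They come from the map $E^k\to(\mathbb P^1)^k\to\operatorname{Sym}^k\mathbb P^1=\mathbb P^k$.

For $u\in\mathbb N^{m+1}$ write $L_u=\sum_ju_jL_j$. Define a domain $T$ and an ideal $J$ by
$$T=\bigoplus_{u\in\mathbb N^{m+1}}T_u,\qquad T_u=H^0(A,L_u),\qquad J=(s_0^N,\dots,s_k^N).$$
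For a power $q$ of $p$, let $T_w^{[q]}$ be the space of $q$-th powers of elements of $T_w$.

**Lemma 5.1.**

1. *The ring $T$ is generated by the $T_u$ with all $u_j\le g+1$.*
2. *If all coordinates of $u$ exceed $gq$, then $T_{u+qw}=T_w^{[q]}T_u$ for every $w\in\mathbb N^{m+1}$.*

*Proof.* (1) Suppose $u_j\ge g+2$. Applying (K1) to a basis of $H^0(L_j)$ gives $T_u=T_{e_j}T_{u-e_j}$. When $u$ is a multiple of $e_{m+1}$, apply (K1) on $E^k$ instead of $A$.

(2) The divisors $L_u-iqL_j$ are ample for $1\le i\le g$. Applying (K1) to the $q$-th powers of a basis of $H^0(L_j)$ gives $T_{u+qe_j}=T_{e_j}^{[q]}T_u$. Now use induction on $|w|$. ∎

The $T_u$ are Riemann–Roch spaces of explicit divisors, so they are computable. By part (1) and elimination, a presentation of $T$ is computable.

For $d\in D$ put $\tilde d=(d,(Q-1)kN)\in\mathbb N^{m+1}$. All coordinates of $\tilde d$ exceed $gQ$, since $(Q-1)kN\ge(Q-1)\sigma=|d|$. For $q=Q^e$ with $e\ge1$, put
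$$U_q=\Big\{\sum_{i=0}^{e-1}Q^i\tilde d_i:\ d_i\in D\Big\}.$$
Consider the following condition on an element $c\in T$:
$$cT_u\subseteq J^{[q]}\quad\text{for all }q=Q^e\text{ and all }u\in U_q.\tag{$*$}$$

**Proposition 5.2.** *Some nonzero $c\in T$ satisfies $(*)$ if and only if $F\ge0$ on $\mathcal C$.*

*Proof.* **Suppose $F\ge0$ on $\mathcal C$.** Take any nonzero $c$ of degree $w=(\sigma+1,\dots,\sigma+1,kN)$. Let $u=(a,(q-1)kN)\in U_q$. Choose any $x'\in\mathcal C$. Then $x=(a+x')/q$ also lies in $\mathcal C$.

Put
$$\Gamma=L_{u+w}=\sum_{j\le m}(a_j+\sigma+1)L_j+qkNH.$$
The divisors $\Gamma-iqNH$ are ample for $0\le i\le k$. By (2), we have $\Gamma-(k+1)qNH=L(M')$, where
$$M'=3qM(x)+\sum_{j\le m}(\sigma+1-x'_j)M_j^+.$$
The second summand is positive definite. By Lemma 4.2(2), the first is positive semidefinite on a subspace of dimension $g-k+1$. So $H^k(L(M'))=0$ by (A3). Applying (K2) to the sections $s_i^{qN}$ gives $T_{u+w}\subseteq J^{[q]}$. Hence $c$ satisfies $(*)$.

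**Suppose $F(x)<0$ for some $x\in\mathcal C$.** Assume that some $c\neq0$ satisfies $(*)$. The ideals $J^{[q]}$ are multigraded, so we may take $c$ homogeneous, say of degree $w$.

Points with purely periodic digit sequences are dense in $\mathcal C$. So we may assume that the digits of $x$ have period $n$. Then $a=(Q^n-1)x$ is an integer vector. Put $\Theta=L(3M(a))$.

Let $q$ run through the powers of $Q^n$, and put $\nu=(q-1)/(Q^n-1)$. Then $u=(\nu a,(q-1)kN)$ lies in $U_q$. For large $q$ and $0\le i\le k$, the divisor
$$L_u-iqNH=\nu\sum_{j\le m}a_jL_j-kNH+(k-i)qNH$$
is ample, and it stays ample after adding $L_w$. By (2),
$$\Delta_\nu:=L_u-(k+1)qNH=\nu\Theta-(k+1)NH.$$

Apply (K2) to $\Gamma=L_u$ and to $\Gamma=L_{u+w}$. Condition $(*)$ then shows that multiplication by $c$,
$$H^k(A,\Delta_\nu)\to H^k(A,\Delta_\nu+L_w),$$
is zero. Let $Y$ be the zero scheme of $c$, so that $\dim Y\le g-1$. The long exact cohomology sequence gives
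$$h^k(A,\Delta_\nu)\le h^{k-1}\big(Y,\mathcal O_Y(\Delta_\nu+L_w)\big)=O(\nu^{g-1}).$$
Here we used the standard bound $h^i(Y,\mathcal F(\nu\Theta))=O(\nu^{\dim Y})$ for a coherent sheaf on a projective scheme. See [La, Example 1.2.33], whose proof works over any field.

On the other hand, $M(a)$ is nonsingular with exactly $k$ negative eigenvalues. So (A2) gives $h^k(A,\Delta_\nu)\sim|\det 3M(a)|\,\nu^g$. This is a contradiction. ∎

### 5.3. Encoding $(*)$ in one element

We now use the coefficients of powers of a generic linear combination. This device also appears in the theory of Frobenius powers [HTW].

Let $h_1,\dots,h_\mu$ be a homogeneous basis of $\bigoplus_{d\in D}T_{\tilde d}$, and put
$$R=T[t_1,\dots,t_\mu,z]\Big/\Big(z^{Q-1}-\sum_jt_jh_j\Big).$$
This ring is free over $T$ on the monomials $t^\beta z^i$ with $0\le i<Q-1$. It therefore embeds in $R_{h_1}=T_{h_1}[t_2,\dots,t_\mu,z]$, and so it is a domain. It is positively graded by
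$$\deg T_u=|u|,\qquad\deg t_j=Q-1,\qquad\deg z=\sigma+kN+1.$$

**Proposition 5.3.** *We have $z\in(JR)^*$ if and only if $P$ has no zero in $\mathbb N^r$.*

*Proof.* For $q=Q^e$,
$$z^q=z\prod_{i=0}^{e-1}\Big(\sum_jt_jh_j\Big)^{Q^i}=\sum_{j_0,\dots,j_{e-1}}\Big(\prod_ih_{j_i}^{Q^i}\Big)\,z\prod_it_{j_i}^{Q^i}.$$
By uniqueness of base-$Q$ expansions, the monomials $z\prod_it_{j_i}^{Q^i}$ are distinct. They belong to the $T$-basis of $R$ because $Q\ge4$. Their coefficients span
$$\sum_{d_0,\dots,d_{e-1}\in D}\ \prod_iT_{\tilde d_i}^{[Q^i]}=\sum_{u\in U_q}T_u.$$
This equality follows from Lemma 5.1(2) by induction on $e$, since all coordinates of an element of $U_q$ exceed $gq$.

Consequently, an element $c\in T$ satisfies $(*)$ if and only if $cz^q\in J^{[q]}R$ for all $q=Q^e$.

If a nonzero $c$ satisfies $(*)$, then $c^pz^q\in J^{[q]}R$ for every power $q\ge Q$ of $p$. So $z\in(JR)^*$.

For the converse we use [HH1, Theorem 3.4]. It says that if $R$ is an $F$-finite domain, $c\ne0$ and $R_c$ is regular, then some power $c'$ of $c$ is a test element. This means that $c'y^q\in\mathfrak a^{[q]}$ for all $q$ whenever $y\in\mathfrak a^*$.

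Choose a nonzero multiple $c\in T$ of $h_1$ such that $T_c$ is regular. Then $R_c$ is a polynomial ring over $T_c$, so it is regular. If $z\in(JR)^*$, some power of $c$ therefore satisfies $(*)$.

Proposition 5.2 and Lemma 4.1 now finish the proof. ∎

*Proof of Theorem D.* Put $J'=JR+R_{>\deg z}$. This is a computable homogeneous $R_+$-primary ideal. In testing whether $z\in J'^*$, we may take $c$ homogeneous. For $q>\deg c$, the degree of $cz^q$ is less than $q(\deg z+1)$. So $z\in J'^*$ if and only if $z\in(JR)^*$, and this is undecidable by Proposition 5.3.

For nested ideals primary to the maximal ideal of an excellent local domain, equality of Hilbert–Kunz multiplicities is equivalent to equality of tight closures [HH2, Theorem 8.17]. Localizing at $R_+$ does not affect membership in the ideals $J'^{[q]}$. So $e_{HK}(J')=e_{HK}(J'+zR)$ if and only if $z\in J'^*$. ∎

## 6. Proof of Theorem C

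Keep $R$, $J$ and $z$ as above. Compute a homogeneous system of parameters $x_1,\dots,x_n$ of $R$. Form the graded *forcing algebra*
$$B=R[Y_0,\dots,Y_k]\Big/\Big(z-\sum_iY_is_i^N\Big).$$
The next lemma is the graded case of Hochster's theorem that tight closure equals solid closure [Ho]. We include the proof.

**Lemma 6.1.** *$H^n_{(x)}(B)\neq0$ if and only if $z\in(JR)^*$.*

*Proof.* Let $S=\mathbb F_p[x_1,\dots,x_n]$, a polynomial ring over which $R$ is finite.

Suppose $H^n_{(x)}(B)=B\otimes_SH^n_{(x)}(S)$ is nonzero. The graded dual of $H^n_{(x)}(S)$ is a shift of $S$. So a nonzero homogeneous functional on the tensor product gives a nonzero $S$-linear map $B\to S$. By adjunction we get a nonzero $R$-linear map $B\to\operatorname{Hom}_S(R,S)$.

The target is finitely generated and torsion-free of rank one, so it embeds in $R$. After precomposing with multiplication by an element of $B$, we obtain an $R$-linear map $\phi:B\to R$ with $c=\phi(1)\ne0$. Applying $\phi$ to $z^q=\sum_iY_i^qs_i^{Nq}$ gives $cz^q\in J^{[q]}R$ for every $q$.

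Conversely, suppose $c\neq0$ and $cz^q=\sum_ir_{i,q}s_i^{Nq}$ for all large $q$. Assume $H^n_{(x)}(B)=0$. Then for some $l$ there is an identity in $B$,
$$(x_1\cdots x_n)^l=\sum_jb_jx_j^{l+1}.$$
Represent the $b_j$ by polynomials in the $Y_i$ of degree at most $d$. Apply the ring map $B\to R_c$ given by $r\mapsto r^q$ on $R$ and $Y_i\mapsto r_{i,q}/c$. We obtain
$$c^d(x_1\cdots x_n)^{lq}\in\big(x_1^{(l+1)q},\dots,x_n^{(l+1)q}\big)R.$$
Choose an $S$-linear map $\psi:R\to S$ with $\psi(c^d)\ne0$. Applying $\psi$ gives $\psi(c^d)\in(x_1^q,\dots,x_n^q)S$ for all large $q$. This is a contradiction. ∎

It remains to replace $B$ by a hypersurface. Write
$$B=\mathbb F_p[x,u]/(f_1,\dots,f_l),$$
where the variables $x_j$ map to the chosen parameters. After adding two variables, we may assume that $f_1=u_1$ and $f_2=u_2$, and that no other $f_j$ involves $u_1$ or $u_2$. Put
$$f=\sum_{j=1}^ly_jf_j,\qquad C=\mathbb F_p[x,u,y]/(f),\qquad I=(x_1,\dots,x_n,y_1,\dots,y_l).$$

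The polynomial $f$ is irreducible, because it is linear in $y_1$ with coefficient $u_1$, and $u_1$ does not divide $f$. Its singular locus lies in $u_1=u_2=y_1=y_2=0$, which has codimension at least $3$ in the hypersurface. So $C$ is a normal domain.

Since $I$ has $n+l$ generators, $\operatorname{cd}(C,I)<n+l$ if and only if
$$H^{n+l}_I(C)=H^n_{(x)}\big(H^l_{(y)}(C)\big)$$
vanishes. Grading by degree in $y$ decomposes $H^l_{(y)}(C)$ into a direct sum of finitely generated $\mathbb F_p[x,u]$-modules. The summand of degree $-l$ is $B$.

After inverting any $f_j$, the ideal $(y)C$ is generated by $l-1$ elements, so $H^l_{(y)}(C)$ becomes zero. Hence each summand is killed by a power of $(f_1,\dots,f_l)$. It therefore has a finite filtration whose quotients are $B$-modules.

The functor $H^n_{(x)}$ is right exact, and on $B$-modules it is $-\otimes_BH^n_{(x)}(B)$. So $H^{n+l}_I(C)=0$ if and only if $H^n_{(x)}(B)=0$. Together with Lemma 6.1 and Proposition 5.3, this gives
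$$\operatorname{cd}(C,I)<n+l\iff z\notin(JR)^*\iff P\text{ has a zero in }\mathbb N^r.$$
Every step from $P$ to $f$ is effective, so the problem is $\Sigma^0_1$-hard.

It also lies in $\Sigma^0_1$. In characteristic $p$, the module $H^s_{(a_1,\dots,a_s)}(C)$ is generated by the Frobenius images of the class of $1/(a_1\cdots a_s)$. So it vanishes if and only if $(a_1\cdots a_s)^j\in(a_1^{j+1},\dots,a_s^{j+1})$ for some $j$. ∎
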